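\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\Db}{\bar D}
\newcommand{\cd}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{On the hydrodynamic limit of vortex moduli spaces}
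\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^2$-metric on the moduli space of $k$ gauged vortices on a closed surface when $k\to\infty$ and the vortices are closely packed. We prove that its geodesics converge to solutions of the incompressible Euler equations, with or without a free boundary. Every smooth Euler flow on the surface arises in this way, and we find the sharp range of the Bradlow parameter for which this happens. We also compute the limit of the holomorphic sectional curvature at a drop of vortices: it is given by the curvature of the surface and the Dirichlet energy of the fluid pressure.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected Riemann surface with a K\"ahler metric of Gauss curvature $K$, and let $\mathcal L\to\Sigma$ be a Hermitian line bundle of degree $k\ge1$. A gauged vortex~\cite{JT} consists of a unitary connection $A$ and a section $\phi$ of $\mathcal L$ such that
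\begin{equation}\label{vort}
\pb_A\phi=0,\qquad {\rm i}\ast F_A=\frac\tau2\,(1-|\phi|^2).
\end{equation}
Here $\tau>0$ is a parameter, and the Higgs field has been scaled to have vacuum value $1$. If $\tau\Vol(\Sigma)>4\pi k$, solutions modulo gauge transformations are classified by the zero divisor of $\phi$, so the moduli space is $\M_k\cong{\rm Sym}^k(\Sigma)$~\cite{Bra,Gar}. It carries a K\"ahler $L^2$-metric~\cite{Sam}, which we normalise as
\begin{equation}\label{metric}
\|X\|^2=\frac4{\tau^2}\int_\Sigma\big(|\dot A|^2+\tau|\dot\phi|^2\big).
\end{equation}
In this formula $X=(\dot A,\dot\phi)$ solves the linearised equations and is orthogonal to the gauge orbit.

The main reason to study this metric is that its geodesics model the slow motion of vortices in the abelian Higgs model~\cite{Stu}. However, the metric is not known explicitly. There are asymptotic descriptions at fixed $k$, for vortices that are far apart~\cite{MS} or close to the bound $\tau\Vol(\Sigma)=4\pi k$~\cite{BM,MR,GS}. B\"okstedt and Rom\~ao~\cite{BR} asked what can be said about its local geometry, and showed by a topological argument that its bisectional curvature cannot be nonnegative when $\Sigma$ has genus $g>1$ and $k\le2g-2$; Biswas~\cite{Bis} removed the restriction on $k$. For large $k$, the known results concern equilibrium. The volume of $\M_k$ gives the equation of state of a gas in which each vortex excludes an area $4\pi/\tau$~\cite{Man,MN}, and a static vortex of high charge looks like a bag of constant magnetic field~\cite{Bol,BG}.

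In this paper we determine the motion and the curvature of closely packed vortices as $k\to\infty$. A vortex has a \emph{density}
\[
\rho:=1-|\phi|^2,\qquad 0<\rho\le1,\qquad\int_\Sigma\rho=\frac{4\pi k}\tau .
\]
A tangent vector has a \emph{current} $j$, which is the electric field $\dot A$ rotated by a right angle and multiplied by $2/\tau$. The direction of rotation is fixed by the continuity equation $\dot\rho+\dv j=0$. We shall compare $(\rho,j)$ with ideal fluid flows of the following kind.

\begin{definition}\label{flow}
A \emph{regular flow} on $[0,T]$ is a smooth family of nonempty, smoothly bounded open sets $\Omega_t\subset\Sigma$, together with a vector field $u$ and a function $P$, both smooth up to the boundary, such that:
\begin{enumerate}[(i)]
\item $\dot u+\nabla_uu=-\nabla P$ and $\dv u=0$ in $\Omega_t$;
\item $\p\Omega_t$ moves with velocity $u$, and $P=0$ on $\p\Omega_t$;
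\item $P>0$ in $\Omega_t$, and ${\rm d}P\ne0$ on $\p\Omega_t$;
\item each component of $\Sigma\setminus\Omega_t$ has constant area.
\end{enumerate}
\end{definition}

We allow $\Omega_t=\Sigma$. A regular flow is then any smooth solution of the Euler equations on $\Sigma$, since a constant may be added to $P$; such solutions exist for all time for all smooth divergence-free initial data~\cite[Ch.~17]{Tay}. Otherwise, (i) and (ii) are the free-boundary Euler equations without gravity or surface tension. Condition (iii) includes the Taylor sign condition, under which they are locally well posed in flat space~\cite{Wu,Lin}. By the maximum principle and Hopf's lemma, (iii) is automatic if $K\ge0$ and $u$ is irrotational and not parallel on any component of $\Omega_t$. Condition (iv) is automatic if $\Sigma\setminus\Omega_t$ is connected.

Our main result is the following.

\begin{theorem}\label{THMeuler}
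Let $(\Omega_t,u,P)$ be a regular flow on $[0,T]$. For each large $k$, let $\gamma_k$ be a geodesic of $\M_k$ with parameter $\tau_k$, where $\tau_k\to\infty$, and denote its density and current by $\rho_k$ and $j_k$. Suppose that at time $t=0$
\begin{equation}\label{prepared}
\rho_k\rightharpoonup\one_{\Omega_0},\qquad j_k\rightharpoonup\one_{\Omega_0}u,\qquad\|\dot\gamma_k\|^2\to\int_{\Omega_0}|u|^2,
\end{equation}
the first two limits being in the sense of distributions. Then, uniformly for $t\in[0,T]$,
\[
\rho_k(t)\to\one_{\Omega_t}\ \text{ in }L^1(\Sigma),\qquad j_k(t)\to\one_{\Omega_t}u(t)\ \text{ in }L^2(\Sigma).
\]
\end{theorem}

The hypothesis (\ref{prepared}) only says that density, momentum and energy converge initially. It can always be met, even when $u$ has vorticity. Let
\[
n_k:=\frac{\tau_k\Vol(\Sigma)}{4\pi}-k
\]
be the unoccupied area, measured in units of the area of one vortex.

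\begin{theorem}\label{THMdata}
For every regular flow there exist parameters $\tau_k$ and geodesics $\gamma_k$ satisfying {\rm(\ref{prepared})}. If $\Omega_0=\Sigma$, such geodesics exist for every sequence $\tau_k$ with
\begin{equation}\label{range}
n_k\to\infty\qquad\text{and}\qquad n_k/k\to0,
\end{equation}
and {\rm(\ref{range})} is also necessary unless $u(0)$ is irrotational.
\end{theorem}

Thus the geodesic flows of the compact K\"ahler manifolds $\M_k$ approximate, on any finite time interval, every smooth geodesic of Arnold's metric on the group of area-preserving diffeomorphisms of $\Sigma$~\cite{Arn}. They also approximate the motion of liquid drops.

The fluid pressure turns out to govern the curvature too. Let $\Omega\ne\Sigma$ be a nonempty, smoothly bounded open set, and put $\tau_k=4\pi k/\Vol(\Omega)$. We say that divisors $Z_k\in\M_k$ \emph{fill} $\Omega$ if they are supported in $\bar\Omega$ and
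\begin{equation}\label{fill}
\frac{4\pi}{\tau_k}\sum_{z\in Z_k}\delta_z\ \rightharpoonup\ \one_\Omega+\tfrac14\Delta H
\end{equation}
for some $H\in L^1(\Sigma)$ that vanishes outside $\Omega$ and is upper semicontinuous and negative in $\Omega$. Every $\Omega$ can be filled: take $H=-\theta d^2$ in $\Omega$, where $d$ is a smooth defining function and $\theta>0$ is small enough for the right-hand side to be a positive measure. A flat disc is also filled by $k$ vortices placed at its centre.

Dragging a vortex along a vector field $u$ on $\Sigma$, and projecting the result orthogonally onto the moduli space, gives a tangent vector $X_u$ (see Section~\ref{drag}). We write $\Hol$ for holomorphic sectional curvature.

\begin{theorem}\label{THMcurv}
Suppose that the divisors $Z_k$ fill $\Omega$. Let $u$ be a smooth vector field on $\Sigma$, not identically zero on $\Omega$, with $\dv u=\curl u=0$ near $\bar\Omega$. Let $P$ be its pressure, defined by $-\Delta P=\frac12\Delta|u|^2$ in $\Omega$ and $P=0$ on $\p\Omega$. Then the vectors $X_u\in T_{Z_k}\M_k$ satisfy $\|X_u\|^2\to\int_\Omega|u|^2$, and
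\[
\lim_{k\to\infty}\Hol(X_u)=\frac{\int_\Omega K|u|^4+4\int_\Omega|\nabla P|^2}{\big(\int_\Omega|u|^2\big)^2}.
\]
\end{theorem}

The proof of Theorem~\ref{THMeuler} uses the modulated energy method, by which Brenier~\cite{Bre} obtained the Euler equations from the Vlasov--Poisson system. The method has since been applied to Coulomb particles~\cite{HI} and to Ginzburg--Landau vortices with first-order dynamics~\cite{Ser}. Our measure of the error in the position of the boundary is a weighted volume of the type used by Fischer and Hensel~\cite{FH}, with the pressure as weight.

The difficulty specific to vortices is that their interaction is neither explicit nor a sum over pairs. It appears in the geodesic equation through two Lagrange multipliers, one for each equation in (\ref{vort}). The multiplier of the second equation acts as a pressure, and is invisible to divergence-free test fields. The multiplier of the first acts as a shear stress. The key step (Proposition~\ref{momentum}) shows that this stress is consistent with the momentum flux $\rho u\otimes u$ of an ideal fluid, up to an error quadratic in the velocity relative to $u$. The estimate is uniform over all of $\M_k$ and in $k$, so no separation of the vortices has to be assumed or propagated.

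\begin{remark}
All our results concern the metric (\ref{metric}) and its geodesics. We do not prove that the geodesic approximation to the field equations~\cite{Stu} is uniform in $k$.
\end{remark}

The paper is organised as follows. Section~\ref{prelim} writes the geometry of $\M_k$ in terms of densities and currents. Section~\ref{balance} contains the key estimate, and Theorem~\ref{THMeuler} is deduced from it in Section~\ref{conv}. Theorems~\ref{THMdata} and~\ref{THMcurv} are proved in Sections~\ref{packed} and~\ref{curv}. Section~\ref{final} gives examples and some questions.

\section{Densities and currents on the moduli space}\label{prelim}

\subsection{Identities and uniform bounds.}
Put $\eps:=2/\sqrt\tau$ and $\kappa:=\eps^2K/2$. We always assume that $\eps\le1$ and $|\kappa|\le\frac12$. Integrals are over $\Sigma$ unless stated otherwise, $\langle\alpha,\beta\rangle=\int\alpha\bar\beta$, and $\|\cdot\|$ is the $L^2$-norm. Constants, including those in $O(\cdot)$, never depend on $k$, on $\eps$ or on the vortex.

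A field of \emph{spin} $s$ is a section of $(T^{1,0}\Sigma)^{\otimes s}$, possibly tensored with $\mathcal L$. In an oriented orthonormal frame, set $\p=\frac12(\nabla_1-{\rm i}\nabla_2)$ and $\pb=\frac12(\nabla_1+{\rm i}\nabla_2)$. These operators lower and raise the spin by one, $-\p$ is the adjoint of $\pb$, and $[\p,\pb]=sK/2$. On functions, $\Delta=4\p\pb$. A real vector field is a field $u=u_1+{\rm i}u_2$ of spin one, so that
\[
u\cdot v=\Re(\bar uv),\qquad 2\p u=\dv u+{\rm i}\curl u .
\]
Let $D$ and $\Db$ be the operators $\eps\p$ and $\eps\pb$ coupled to $A$. Equations (\ref{vort}) become
\[
\Db\phi=0,\qquad[D,\Db]=\rho+s\kappa\quad\text{on $\mathcal L$-valued fields of spin }s.
\]
We write $f:=D\phi$, which has spin $-1$, and $\Lambda:=1-D\Db$. We also need two positive operators,
\[
\Delta_0:=-\eps^2\p\pb+|\phi|^2,\qquad\Delta_1:=-\Db D+|\phi|^2=\Lambda+\kappa,
\]
acting on functions and on $\mathcal L$-valued fields of spin one, respectively. Differentiating the vortex equations gives
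\begin{equation}\label{ids}
\Db f=-\rho\phi,\qquad\eps\p\rho=-\bar\phi f,\qquad\Delta_0\rho=|f|^2,\qquad\Lambda f=2\rho f.
\end{equation}

\begin{lemma}\label{bounds}
\begin{enumerate}[{\rm(a)}]
\item $0<\rho\le1$, $|f|\le2\rho+\sup|\kappa|$, and $\|\Db f\|^2\le\|f\|^2=\int\rho(1-\rho)$.
\item For $\zeta$ of spin one, $\sup|\zeta|\le4\sup|\Delta_1\zeta|$ and $\|\zeta\|^2+\|\Db\zeta\|^2\le2\langle\Delta_1\zeta,\zeta\rangle$.
\item For a fixed smooth tensor field $b$, and $\mathcal L$-valued fields $\xi,\zeta$ of matching spins,
\[
|\langle b\Lambda\xi,\zeta\rangle-\langle b\xi,\Lambda\zeta\rangle|\le C\eps\big(\|\Db\xi\|\,\|\zeta\|+\|\xi\|\,\|\Db\zeta\|\big).
\]
\item For real functions $a$ and $q$,
\[
\langle\Delta_0(a\rho),a\rho\rangle=\int\big(a^2\rho|f|^2+\eps^2\rho^2|\p a|^2\big),\qquad\int|f|^2q^2\le\langle\Delta_0q,q\rangle .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Positivity of $\rho$ follows from $\Delta_0\rho=|f|^2$ and the strong maximum principle. Integrating the same equation gives the formula for $\|f\|^2$, and $|\Db f|^2=\rho^2(1-\rho)$.

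Let $L=-\frac12(D\Db+\Db D)=\frac14\eps^2\nabla_A^*\nabla_A$. By (\ref{ids}), $(L+|\phi|^2)f=\frac12(3\rho-\kappa)f$. Where $f\ne0$, Kato's inequality therefore gives
\[
\Delta_0(|f|-2\rho)\le|f|\big(\tfrac32\rho+\tfrac12|\kappa|-2|f|\big).
\]
At a maximum of $|f|-2\rho$ with value greater than $\sup|\kappa|$, the left side would be nonnegative and the right side negative. This proves (a).

For (b), apply the maximum principle to $\Delta_1=L+\frac12(1+|\phi|^2+\kappa)$, and integrate $\Delta_1=\Lambda+\kappa$ by parts. The difference in (c) equals $\eps\langle\Db\xi,(\pb\bar b)\zeta\rangle-\eps\langle(\pb b)\xi,\Db\zeta\rangle$. The identity in (d) is an integration by parts using $\Delta_0\rho=|f|^2$, and the inequality follows on taking $a=q/\rho$.
\end{proof}

\subsection{Geodesics and curvature.}
We describe a variation of $(A,\phi)$ by the pair $X=(j,\psi)$, where $\psi=\eps\dot\phi$ and $-j/\eps$ is the variation of $\Db$. Then $j$ is the current, and $\|X\|^2=\|j\|^2+\|\psi\|^2$. Define
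\[
\cd_0q=(\eps\pb q,\phi q),\qquad\cd_1(j,\psi)=\Db\psi-j\phi,\qquad\text{so that}\qquad\cd_1^*\chi=(-\bar\phi\chi,-D\chi).
\]
We have $\cd_1\cd_0=0$, $\cd_0^*\cd_0=\Delta_0$ and $\cd_1\cd_1^*=\Delta_1$. Infinitesimal gauge transformations are the vectors $\cd_0q$ with $q$ imaginary. The tangent space to $\M_k$ is $\ker\cd_1\cap\ker\cd_0^*$; that is,
\begin{equation}\label{tangent}
\Db\psi=j\phi,\qquad\eps\p j=\bar\phi\psi .
\end{equation}
These equations imply
\begin{equation}\label{tids}
\dot\rho=-\dv j,\qquad\Lambda\psi=\rho\psi-jf,\qquad\eps\pb(\bar\phi\psi)=\bar f\psi+|\phi|^2j .
\end{equation}

The next proposition is the standard description of a K\"ahler quotient; curvature formulas of this type appear in~\cite{BS,Bec}. We include the derivation to fix the constants.

\begin{proposition}\label{quotient}
For a tangent vector $X=(j,\psi)$, define $p$ and $\chi$ by
\begin{equation}\label{mult}
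\Delta_0p=|\psi|^2,\qquad\Delta_1\chi=2j\psi .
\end{equation}
Along the horizontal lift of a geodesic, $\eps\dot X=-\cd_0p+\cd_1^*\chi$. In particular,
\begin{equation}\label{geod}
\p_tj=-\pb p-\eps^{-1}\bar\phi\chi .
\end{equation}
Moreover,
\begin{equation}\label{holsec}
\Hol(X)\,\|X\|^4=\eps^{-2}\big(4\langle\Delta_0p,p\rangle-2\langle\Delta_1\chi,\chi\rangle\big).
\end{equation}
\end{proposition}

\begin{proof}
The solutions of (\ref{vort}) form a submanifold $\mathcal V$ of the flat space of all fields, and $\mathcal V\to\M_k$ is a Riemannian submersion. So the horizontal lift of a geodesic has acceleration normal to $\mathcal V$. Thus $\eps\dot X=-\cd_0p+\cd_1^*\chi$ for some real $p$ and some $\chi$. Differentiating (\ref{tangent}) in time gives $\eps\cd_0^*\dot X=-|\psi|^2$ and $\eps\cd_1\dot X=2j\psi$, which is (\ref{mult}).

The same differentiation shows that $\eps$ times the second fundamental form of $\mathcal V$ takes the values
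\[
-\cd_0p+\cd_1^*\chi,\qquad-\cd_0p-\cd_1^*\chi,\qquad{\rm i}\cd_1^*\chi
\]
on $(X,X)$, $({\rm i}X,{\rm i}X)$ and $(X,{\rm i}X)$. It also shows that the vertical part of the derivative along $X$ of a horizontal extension of ${\rm i}X$ is $-\eps^{-1}\cd_0({\rm i}p)$. Gauss's equation therefore contributes $\eps^{-2}(\|\cd_0p\|^2-2\|\cd_1^*\chi\|^2)$, and O'Neill's formula adds $3\eps^{-2}\|\cd_0p\|^2$.
\end{proof}

\subsection{Dragging a vortex along a vector field.}\label{drag}
Let $u$ be a fixed smooth vector field. Minus the covariant Lie derivative of a vortex along $u$ is the pair
\[
Y_u:=(\rho u,-uf).
\]
We let $X_u$ be its orthogonal projection onto the tangent space of $\M_k$. For any tangent vector $X$, the \emph{relative velocity} is
\[
X'=(j',\psi'):=X-Y_u=(j-\rho u,\ \psi+uf).
\]
We denote by $\lambda$ the lowest eigenvalue of $\eps^{-2}\Delta_0=-\p\pb+\eps^{-2}|\phi|^2$.

\begin{lemma}\label{relative}
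\begin{enumerate}[{\rm(a)}]
\item If $X$ is tangent with $\|X\|\le M$, and $R$ is a fixed smooth vector field, then
\begin{gather*}
\|X'\|^2=\|X\|^2-2\int u\cdot j+\int\rho|u|^2+O(\eps^2),\\
\Big|\int R\cdot j'\Big|\le C\|\rho R\|\,\|X'\|+O(\eps^2).
\end{gather*}
\item We have $X_u-Y_u=\cd_0q+\cd_1^*\xi$, where $\Delta_0q=\eps\rho\,\p u$ and $\Delta_1\xi=\eps f\,\pb u$. Hence
\[
\|X_u-Y_u\|\le\lambda^{-1/2}\|\rho\,\p u\|+C\eps\|f\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{ids}), (\ref{tangent}) and (\ref{tids}),
\[
\rho j-\bar f\psi=j-\eps^2\pb\p j,\qquad\rho^2+|f|^2=\rho-\eps^2\p\pb\rho .
\]
Insert these into $\Re\langle X,Y_u\rangle=\int u\cdot(\rho j-\bar f\psi)$ and $\|Y_u\|^2=\int|u|^2(\rho^2+|f|^2)$, and move the derivatives onto $u$. This gives the first formula. In the same way,
\[
\int R\cdot j'=\int R\cdot(\rho j'-\bar f\psi')+O(\eps^2),
\]
and Lemma~\ref{bounds}(a) gives the second. For (b), equations (\ref{ids}) give $\cd_0^*Y_u=-\eps\rho\,\p u$ and $\cd_1Y_u=-\eps f\,\pb u$. The estimate follows from $\Delta_0\ge\eps^2\lambda$ and $\Delta_1\ge\frac12$.
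\end{proof}

\section{The balance of momentum}\label{balance}

Let $u$ now be a smooth divergence-free vector field on $\Sigma$, depending on $t\in[0,T]$. Along a geodesic with velocity $X$, set
\[
E:=\|X\|^2-2\int u\cdot j+\int\rho|u|^2 .
\]
By Lemma~\ref{relative}, $E=\|X'\|^2+O(\eps^2)$.

\begin{proposition}\label{momentum}
Along every geodesic of $\M_k$ with $\|X\|\le M$,
\[
\frac{{\rm d}E}{{\rm d}t}=-2\int(\dot u+\nabla_uu)\cdot j'+O\big(\|X'\|^2+\eps\big).
\]
The implied constant depends only on $\Sigma$, $u$ and $M$.
\end{proposition}

\begin{proof}
Since $p$ is real and $\dv u=0$, the first term in (\ref{geod}) is orthogonal to $u$. So
\begin{equation}\label{mom1}
\int u\cdot\p_tj=-\eps^{-1}\Re\langle\chi,u\phi\rangle .
\end{equation}
Put $\sigma=\pb u$, and define $\zeta$ by
\[
\Delta_1\zeta=D(\sigma\phi)-\eps^{-1}\kappa u\phi .
\]
The right-hand side is uniformly bounded, because $|\phi|$ and $|f|$ are. By Lemma~\ref{bounds}(b), so are $\sup|\zeta|$ and $\|\Db\zeta\|$.

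The field $\zeta$ has been chosen so that $\Delta_1(u\phi+\eps\zeta)=u\phi$. Therefore $\langle\chi,u\phi\rangle=\langle2j\psi,u\phi+\eps\zeta\rangle$, by (\ref{mult}). Since $2j\bar\phi\psi=\eps\p(j^2)$, we obtain
\begin{equation}\label{mom2}
-\eps^{-1}\langle\chi,u\phi\rangle=\int\bar\sigma j^2-\langle2j\psi,\zeta\rangle .
\end{equation}

Next we pass to the relative velocity. Expanding $j'\psi'$ and using the formulas for $\Lambda\psi$ and $\Lambda f$ gives the exact identity
\[
2j\psi=2j'\psi'+2u(\rho\psi-jf)+2u^2\rho f=2j'\psi'+2u\Lambda\psi+u^2\Lambda f .
\]
The first term pairs with $\zeta$ to give $O(\|X'\|^2)$. The $L^2$-norms of $\psi$, $\Db\psi=j\phi$, $f$ and $\Db f$ are bounded, so Lemma~\ref{bounds}(c) applies to the other two:
\begin{align*}
\langle2u\Lambda\psi+u^2\Lambda f,\zeta\rangle
&=\langle2u\psi+u^2f,\Delta_1\zeta\rangle+O(\eps)\\
&=-\langle\Db(2u\psi+u^2f),\sigma\phi\rangle+O(\eps)\\
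&=-\int\bar\sigma\,|\phi|^2(2uj-\rho u^2)+O(\eps).
\end{align*}
On the other hand, $j^2=j'^2+\rho(2uj-\rho u^2)$. Since $\rho+|\phi|^2=1$, equations (\ref{mom1}) and (\ref{mom2}) combine to
\[
\int u\cdot\p_tj=\Re\int\bar\sigma\,(2uj-\rho u^2)+O\big(\|X'\|^2+\eps\big).
\]

As $\p u$ is imaginary, any two vectors $v,w$ satisfy $2\Re(\bar\sigma vw)=v\cdot\nabla_wu+w\cdot\nabla_vu$. Hence
\[
\frac{\rm d}{{\rm d}t}\int u\cdot j=\int\big(\dot u\cdot j+j\cdot\nabla_uu+u\cdot\nabla_ju-\rho u\cdot\nabla_uu\big)+O\big(\|X'\|^2+\eps\big).
\]
Finally, $\|X\|$ is constant, and the continuity equation gives
\[
\frac{\rm d}{{\rm d}t}\int\rho|u|^2=2\int(\rho u\cdot\dot u+u\cdot\nabla_ju).
\]
The proposition follows from the last two formulas.
\end{proof}

\section{Convergence of geodesics}\label{conv}

Fix a regular flow $(\Omega_t,u,P)$. We first extend it to the whole surface.

The $1$-form $\iota_u{\rm vol}$ is closed on $\bar\Omega_t$. The image of its class under the connecting map $H^1(\bar\Omega_t;\mathbb R)\to H^2(\Sigma,\bar\Omega_t;\mathbb R)$ records the fluxes of $u$ into the components of the complement. These vanish by Definition~\ref{flow}(iv). So $\iota_u{\rm vol}$ is the restriction of a closed form on $\Sigma$ plus the differential of a function on $\bar\Omega_t$, and both can be chosen smooth in $t$. Extending this function, we extend $u$ to a smooth divergence-free field on $[0,T]\times\Sigma$.

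By Definition~\ref{flow}(iii), we can also extend $P$ smoothly so that $P<0$ outside $\bar\Omega_t$. Every smooth function that vanishes on the boundaries $\p\Omega_t$ is then $O(|P|)$. In particular, the quantities
\[
Q:=\dot P+u\cdot\nabla P,\qquad R:=\dot u+\nabla_uu+\nabla P
\]
satisfy
\begin{equation}\label{residual}
|Q|\le C|P|,\qquad|R|\le C|P|\,(1-\one_{\Omega_t}).
\end{equation}

Since $0\le\rho\le1$, the function $\one_{\Omega_t}-\rho$ has the same sign as $P$. Therefore
\[
V:=\int P(\one_{\Omega_t}-\rho)=\int|P|\,|\one_{\Omega_t}-\rho|
\]
measures the distance from $\rho$ to $\one_{\Omega_t}$.

\begin{proposition}\label{gronwall}
Along every geodesic with $\|X\|\le M$, and for all $t\in[0,T]$,
\[
\|X'(t)\|^2+V(t)\le C\big(\|X'(0)\|^2+V(0)+\eps\big).
\]
The constant depends only on $\Sigma$, the flow and $M$.
\end{proposition}

\begin{proof}
The domain is transported by the divergence-free field $u$, so $\frac{\rm d}{{\rm d}t}\int_{\Omega_t}P=\int_{\Omega_t}Q$. The continuity equation gives $\frac{\rm d}{{\rm d}t}\int P\rho=\int(Q\rho+\nabla P\cdot j')$. Thus
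\[
\frac{{\rm d}V}{{\rm d}t}=\int Q(\one_{\Omega_t}-\rho)-\int\nabla P\cdot j'.
\]
Add twice this equation to Proposition~\ref{momentum}, where $\dot u+\nabla_uu=R-\nabla P$. The terms containing $\nabla P$ cancel, leaving
\[
\frac{\rm d}{{\rm d}t}(E+2V)=2\int Q(\one_{\Omega_t}-\rho)-2\int R\cdot j'+O\big(\|X'\|^2+\eps\big).
\]
By (\ref{residual}), the first integral is $O(V)$, and $\|\rho R\|^2\le CV$. By Lemma~\ref{relative}(a), the second integral is then $O(\|X'\|^2+V+\eps^2)$. Since $E=\|X'\|^2+O(\eps^2)$, Gronwall's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THMeuler}]
By (\ref{prepared}), the speeds are bounded, and $E(0)$ and $V(0)$ tend to zero. Proposition~\ref{gronwall} shows that $\|X'\|$ and $V$ tend to zero uniformly on $[0,T]$. The set $\{|P|<\delta\}$ has area $O(\delta)$, so
\[
\|\rho_k-\one_{\Omega_t}\|_{L^1}\le C\delta+V/\delta\qquad\text{for all }\delta>0.
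\]
Hence $\|\rho_k-\one_{\Omega_t}\|_{L^1}\le C\sqrt V\to0$. Finally, $\|j_k-\rho_ku\|\le\|X'\|\to0$.
\end{proof}

\section{Closely packed vortices}\label{packed}

We now construct initial data. Note that if $\rho_k\rightharpoonup\one_\Omega$, then $\rho_k\to\one_\Omega$ in $L^1$, since $0\le\rho_k\le1$. In that case $\|f\|\to0$ by Lemma~\ref{bounds}(a). So Lemma~\ref{relative}(b) has the following consequence:
\begin{equation}\label{criterion}
\text{if $\rho_k\rightharpoonup\one_{\Omega_0}$ and $\lambda_k\to\infty$, the vectors $X_{u(0)}$ satisfy (\ref{prepared}).}
\end{equation}

For a vortex with divisor $Z_k$, put
\[
\nu_k=\pi\eps^2\sum_{z\in Z_k}\delta_z,\qquad H_k=\eps^2\log|\phi|^2\le0 .
\]
The Poincar\'e--Lelong formula reads $\p\pb H_k=\nu_k-\rho_k$. The next lemma identifies the limiting density as what potential theorists call the partial balayage of the limiting divisor~\cite{GuS}.

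\begin{lemma}\label{balayage}
Let $0\le\varrho\le1$ be a measurable function with $0<\int\varrho<\Vol(\Sigma)$, and take $\tau_k=4\pi k/\int\varrho$. Suppose that $\nu_k\rightharpoonup\varrho+\p\pb H$, where $H\in L^1(\Sigma)$, $H\le0$ and $H(1-\varrho)=0$. Then:
\begin{enumerate}[{\rm(a)}]
\item $\rho_k\rightharpoonup\varrho$, and $H_k\to H$ in $L^1$;
\item $\liminf\lambda_k>0$, and $\lambda_k\to\infty$ if $\varrho<1$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde H_k$ solve $\p\pb\tilde H_k=\nu_k-\varrho$ and have the same mean as $H$. The Green operator is compact from measures to $L^1$, so $\tilde H_k\to H$ in $L^1$. The difference $G=H_k-\tilde H_k$ satisfies $\p\pb G=\varrho-\rho_k$, whence
\[
\|\p G\|^2=\int(\tilde H_k-H)(\varrho-\rho_k)+\int H(\varrho-\rho_k)+\int|H_k|(\varrho-\rho_k).
\]
The first integral tends to zero. The second is nonpositive, because $\varrho=1$ wherever $H\ne0$. The integrand of the third is at most $\eps^2|\phi|^2\big|\log|\phi|^2\big|\le\eps^2$. So $\|\p G\|\to0$. It follows that $\rho_k\rightharpoonup\varrho$, and that $H_k-H-c_k\to0$ in $L^1$ for some constants $c_k$.

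On the set $S=\{\varrho<1\}$ we have $H=0$ and $H_k\le0$, so $\limsup c_k\le0$. If $c_k\le-c<0$ along a subsequence, then $|\phi|^2=\exp(H_k/\eps^2)$ tends to zero in measure on $S$. This contradicts $|\phi|^2\rightharpoonup1-\varrho$, and (a) is proved.

Suppose that $\lambda_k$ is bounded along a subsequence. The normalised ground states are then bounded in $W^{1,2}$. A subsequence converges in $L^2$ to some $q\ne0$ with $\int(1-\varrho)q^2=0$. This is impossible if $\varrho<1$ almost everywhere. It is also impossible if $\lambda_k\to0$, since $q$ is then constant.
\end{proof}

When the vortices cover the whole surface, a different argument gives the sharp range of parameters.

\begin{lemma}\label{random}
If $n_k\to\infty$, there are vortices in $\M_k$ with $\lambda_k\to\infty$.
\end{lemma}

\begin{proof}
Write ${\rm av}$ for the average over $\Sigma$. Fix a holomorphic line bundle of degree one with a metric of constant curvature. By~\cite{Zel}, the Bergman density $B_k$ of its $k$th power is such that $B_k/k$ converges uniformly to a positive constant. A standard Gaussian holomorphic section $s$ of this power satisfies $\mathbb E|s|^2=B_k$, and $\mathbb E\log|s|^2=\log B_k-\gamma$, where $\gamma$ is Euler's constant. By Jensen's inequality we can therefore choose $s$ with
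\[
\log{\rm av}|s|^2-{\rm av}\log|s|^2\le C_0,
\]
where $C_0$ is independent of $k$.

Take the vortex with the same divisor as $s$. Put
\[
\delta={\rm av}|\phi|^2=\pi\eps^2n_k/\Vol(\Sigma),\qquad w=|\phi|^2/\delta .
\]
The function $G=\log w-\log|s|^2$ is smooth and satisfies $\eps^2\p\pb G=\delta(w-1)$. So ${\rm av}\big(G(w-1)\big)\le0$. Combining this with the entropy inequality ${\rm av}(w\log|s|^2)\le{\rm av}(w\log w)+\log{\rm av}|s|^2$, we get
\[
{\rm av}\big((w-1)\log w\big)\le{\rm av}\big((w-1)\log|s|^2\big)\le{\rm av}(w\log w)+C_0 .
\]
Hence ${\rm av}\log w\ge-C_0$. Since ${\rm av}\,w=1$, the set $\{w<\theta\}$ has area at most $C/|\log\theta|$ for $0<\theta<1$.

If $\lambda_k$ were bounded along a subsequence, the normalised ground states $q$ would be bounded in $W^{1,2}$, and so in $L^4$. Then
\[
1=\int_{w\ge\theta}q^2+\int_{w<\theta}q^2\le\frac{\lambda_k\eps^2}{\theta\delta}+\frac C{|\log\theta|^{1/2}}.
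\]
This is false for small $\theta$ and large $k$, because $\delta/\eps^2\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THMdata}]
Fix $0<\delta<1$ and put $\varrho=(1-\delta)\one_{\Omega_0}$. Choose $\tau_k$ as in Lemma~\ref{balayage}, and divisors with $\nu_k\rightharpoonup\varrho$. The lemma, with $H=0$, gives $\rho_k\rightharpoonup\varrho$ and $\lambda_k\to\infty$. Letting $\delta$ tend to zero slowly enough with $k$, we obtain vortices with $\rho_k\rightharpoonup\one_{\Omega_0}$ and $\lambda_k\to\infty$. Now apply (\ref{criterion}).

Suppose that $\Omega_0=\Sigma$. For every vortex, ${\rm av}(1-\rho_k)=n_k/(k+n_k)$. So $\rho_k\rightharpoonup1$ if and only if $n_k/k\to0$. Under (\ref{range}), Lemma~\ref{random} and (\ref{criterion}) provide the required geodesics.

Conversely, assume (\ref{prepared}). Lower semicontinuity of $\|j_k\|$ forces $\|\psi_k\|\to0$ at $t=0$. By (\ref{tangent}),
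\[
\|\p j_k\|_{L^1}\le\eps^{-1}\|\phi\|\,\|\psi_k\|=\sqrt{\pi n_k}\,\|\psi_k\|.
\]
If $n_k$ has a bounded subsequence, then $\p u(0)=0$, so $u(0)$ is irrotational.
\end{proof}

\section{Curvature and pressure}\label{curv}

Throughout this section $\Omega$, $Z_k$ and $u$ are as in Theorem~\ref{THMcurv}. We write $X=X_u=(j,\psi)$ and $X'=X_u-Y_u$. Lemma~\ref{balayage} applies with $\varrho=\one_\Omega$. Thus $\rho\to\one_\Omega$ in $L^1$, $\|f\|\to0$, and $\lambda_k\ge c>0$.

\begin{lemma}\label{sharp}
\begin{enumerate}[{\rm(a)}]
\item $\eps^{-2}|\phi|^2\to0$ uniformly on compact subsets of $\Omega$.
\item $\rho=O(e^{-c/\eps})$ on each compact subset of $\Sigma\setminus\bar\Omega$, for some $c>0$.
\item $\|X'\|=o(\eps)$ and $\sup|X'|=O(\eps)$. In particular, $\|X'\|_{L^4}^2=o(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\p\pb H_k\ge-1$ and $H_k\to H$ in $L^1$. By Hartogs' lemma, on each compact subset of $\Omega$ the functions $H_k$ are eventually bounded above by a negative constant. This gives (a).

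Outside $\bar\Omega$, the function $w=-\log|\phi|^2\ge\rho$ is smooth and satisfies $\eps^2\p\pb w=1-e^{-w}$. So $\eps^2w$ is subharmonic and nonnegative there. It tends to zero in $L^1$, hence locally uniformly. Take a small ball of fixed radius $r$ outside $\bar\Omega$, let $d$ be the distance from its centre, and fix a small $\theta>0$. Comparison with the supersolution $1+\theta\eps^{-2}d^2$ shows that $w\le1$ at the centre for large $k$. Hence $w\le1$ on compact sets, and there $\eps^2\p\pb w\ge w/2$. Comparison with $\cosh(\theta d/\eps)/\cosh(\theta r/\eps)$ now gives (b).

For (c), use Lemma~\ref{relative}(b). Since $\p u=0$ near $\bar\Omega$, the function $\rho\,\p u$ is exponentially small. Since $\lambda_k\ge c$, the solution $q$ is exponentially small in $L^2$. Elliptic estimates lose only powers of $\eps$, so $q$ is exponentially small in $C^1$. The other term satisfies $\|\cd_1^*\xi\|\le C\eps\|f\|=o(\eps)$.

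By Lemma~\ref{bounds}, $\xi$ and $\Delta_1\xi$ are uniformly $O(\eps)$. After rescaling a ball of radius $\eps$ to unit size, the connection has bounded curvature. The interior $W^{2,4}$-estimate in a Coulomb gauge then gives $\sup|D\xi|=O(\eps)$.
\end{proof}

The two terms in (\ref{holsec}) cancel to leading order. To isolate the cancellation, put $a=|u|^2$ and approximate the solutions of (\ref{mult}) by
\[
p_1=a\rho,\qquad\chi_1=-u^2f .
\]
Denote the errors by $S_0=|\psi|^2-\Delta_0p_1$ and $S_1=2j\psi-\Delta_1\chi_1$, and write $|S|_i^2=\langle\Delta_i^{-1}S,S\rangle$ for the dual norms. Completing squares in (\ref{holsec}) gives
\begin{equation}\label{split}
\eps^2\Hol(X)\,\|X\|^4=2I+4|S_0|_0^2-2|S_1|_1^2,
\end{equation}
where
\[
I=4\langle p_1,|\psi|^2\rangle-2\langle\Delta_0p_1,p_1\rangle-2\Re\langle2j\psi,\chi_1\rangle+\langle\Delta_1\chi_1,\chi_1\rangle .
\]
We shall use the expansions
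\begin{equation}\label{expand}
\begin{aligned}
|\psi|^2&=a|f|^2-2\Re(\bar u\bar f\psi')+|\psi'|^2,\\
2j\psi&=-2\rho u^2f+2u(\rho\psi'-j'f)+2j'\psi'.
\end{aligned}
\end{equation}

\begin{lemma}\label{errors}
$\eps^{-2}|S_1|_1^2\to0$ and $\eps^{-2}|S_0|_0^2\to\int_\Omega|\nabla P|^2$.
\end{lemma}

\begin{proof}
Since $\Lambda f=2\rho f$, Lemma~\ref{bounds} gives $|\Delta_1(u^2f)-2\rho u^2f|_1\le C\eps\|f\|=o(\eps)$. By (\ref{expand}) and Lemma~\ref{sharp}(c), the remaining terms of $S_1$ are $o(\eps)$ in $L^2$. This proves the first claim.

By (\ref{ids}) and (\ref{expand}),
\[
S_0=-2\Re(\bar u\bar f\psi')+|\psi'|^2-2\eps\Re(\phi\bar f\,\p a)+\eps^2\rho\,\p\pb a .
\]
For real $q$, the quantity $\langle\Delta_0q,q\rangle$ bounds each of $\|fq\|^2$, $c\eps^2\|q\|^2$ and $\|\phi q\|^2$; the first bound is Lemma~\ref{bounds}(d). So the first three terms have dual norms
\[
O(\|\psi'\|),\qquad O(\eps^{-1}\|\psi'\|_{L^4}^2),\qquad O(\eps\|f\|),
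\]
all of which are $o(\eps)$. For the last term,
\[
\eps^{-2}|\eps^2\rho\,\p\pb a|_0^2=\sup_q\int\big(2q\rho\,\p\pb a-|\p q|^2-\eps^{-2}|\phi|^2q^2\big).
\]
We claim that this converges to
\[
\sup_{q\in W^{1,2}_0(\Omega)}\int_\Omega\big(2q\,\p\pb a-|\p q|^2\big).
\]
The lower bound follows by testing with $q\in C_c^\infty(\Omega)$ and using Lemma~\ref{sharp}(a). For the upper bound, the maximisers are bounded in $W^{1,2}$ and satisfy $\|\phi q\|=O(\eps)$. Their weak limits therefore vanish outside $\Omega$, and so lie in $W_0^{1,2}(\Omega)$. The claim follows by weak lower semicontinuity. The last supremum is attained at $q=2P$, and equals $\int_\Omega|\nabla P|^2$.
\end{proof}

\begin{lemma}\label{local}
$\eps^{-2}I\to\frac12\int_\Omega K|u|^4$.
\end{lemma}

\begin{proof}
We write $\equiv$ for equality up to $o(\eps^2)$. By Lemma~\ref{sharp}(b), we may use $\p u=0$ in any term that contains a factor $\rho$. Put
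\[
N=\int a^2\rho|f|^2,\qquad W=\eps^2\int\rho^2\,\p\pb(a^2).
\]
By (\ref{expand}) and Lemma~\ref{bounds}(d), the first three terms of $I$ are
\begin{align*}
4\langle p_1,|\psi|^2\rangle&\equiv4N-8\Re\int a\bar u\,\rho\bar f\psi',\\
-2\langle\Delta_0p_1,p_1\rangle&=-2N-2\eps^2\int\rho^2|\p a|^2,\\
-2\Re\langle2j\psi,\chi_1\rangle&\equiv-4N+4\Re\int a\bar u\,(\rho\bar f\psi'-|f|^2j').
\end{align*}

For the fourth, we have $\Db\chi_1=u^2\rho\phi-\eps f\,\pb(u^2)$ and $\eps^2\|f\|^2\equiv0$. Hence
\[
\langle\Delta_1\chi_1,\chi_1\rangle\equiv\int a^2(\rho^2|\phi|^2+|f|^2)+\eps^2\Re\int\bar u^2\,\pb(u^2)\,\p(\rho^2).
\]
By (\ref{ids}), $\rho^2|\phi|^2+|f|^2=2\rho|f|^2+\frac12\eps^2\p\pb(\rho^2)$. Where $\p u=0$, we have $\bar u^2\pb(u^2)=\pb(a^2)$. Integrating by parts,
\[
\langle\Delta_1\chi_1,\chi_1\rangle\equiv2N+\tfrac12W-W .
\]

When the four terms are added, $N$ cancels:
\begin{equation}\label{Isum}
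I\equiv-2\eps^2\int\rho^2|\p a|^2-\tfrac12W-4\Re\int b\,(\rho\bar f\psi'+|f|^2j'),\qquad b:=a\bar u .
\end{equation}
The last bracket is a divergence. Indeed, by (\ref{ids}) and (\ref{tangent}),
\[
\rho\bar f\psi'+|f|^2j'=\rho\bar f\psi+|f|^2j=\eps\pb(\rho\bar\phi\psi)+\eps\p(j\phi\bar f).
\]
After integration by parts we may replace $(j,\psi)$ by $(\rho u,-uf)$, at a cost of $O(\eps\|X'\|)=o(\eps^2)$. This gives
\[
\int b\,(\rho\bar f\psi'+|f|^2j')\equiv\frac{\eps^2}2\int\big(u\,\p b\;\pb(\rho^2)-u\,\pb b\;\p(\rho^2)\big)\equiv-\tfrac14W,
\]
because $u\,\p b=\p(a^2)$ and $u\,\pb b=\frac12\pb(a^2)$ where $\p u=0$. Substituting in (\ref{Isum}), and using $\rho\to\one_\Omega$,
\[
\eps^{-2}I\to\int_\Omega\big(\tfrac12\p\pb(a^2)-2|\p a|^2\big)=\int_\Omega\big(a\,\p\pb a-|\p a|^2\big).
\]
In $\Omega$ we have $|\p a|^2=a|\pb u|^2$ and $\p\pb a=|\pb u|^2+\frac12Ka$. So the last integrand is $\frac12Ka^2$.
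\end{proof}

\begin{proof}[Proof of Theorem~\ref{THMcurv}]
Since $\|X'\|\to0$ and $\|f\|\to0$, we have $\|X\|^2\to\int_\Omega|u|^2$. Now insert Lemmas~\ref{errors} and~\ref{local} into (\ref{split}).
\end{proof}

\section{Drops of vortices}\label{final}

We finish with two illustrations of Theorem~\ref{THMcurv}.

\begin{example}
Let $\Omega$ be a unit disc in a flat torus, filled by $k$ vortices at its centre, and let $u=\bar z$ near $\bar\Omega$. Then $P=\frac12(1-|z|^2)$, and both $\int_\Omega|u|^2$ and $\int_\Omega|\nabla P|^2$ equal $\pi/2$. So $\Hol(X_u)\to8/\pi$.

This value can be checked against classical hydrodynamics. The field $u$ deforms the disc into an ellipse. On the space of centred ellipses with semi-axes $e^{\pm s}$ and inclination $\vartheta$, the kinetic energy of irrotational flow defines the metric
\[
\frac\pi2\Big(\cosh2s\;{\rm d}s^2+\frac{\sinh^22s}{\cosh2s}\,{\rm d}\vartheta^2\Big).
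\]
Its Gauss curvature at $s=0$ is $8/\pi$.
\end{example}

\begin{example}
Let $\Sigma$ have genus $g>1$. Let $\Omega$ be a disc of small radius $r$ around a point where $K<0$, and let $u$ be, near this point, the gradient of a harmonic function. If $u$ does not vanish at the centre, then $\int_\Omega K|u|^4\le-cr^2$, whereas $\int_\Omega|\nabla P|^2=O(r^4)$. If $u$ has a simple zero at the centre, then $\int_\Omega K|u|^4=O(r^6)$, whereas $\int_\Omega|\nabla P|^2\ge cr^4$.

For large $k$, therefore, the holomorphic sectional curvature takes both signs at any divisor of a sequence filling $\Omega$. It is negative in the directions that translate the drop, and positive in those that shear it. This exhibits explicitly, for the vortex metric, the negative curvature whose existence is guaranteed by~\cite{BR,Bis}.
\end{example}

Several questions remain. Geodesics of $\M_k$ exist for all time, while a drop may lose regularity, touch itself or develop negative pressure. It would be interesting to know which continuation of the flow the vortices select. Theorem~\ref{THMdata} also shows that, when $n_k$ stays bounded, vorticity cannot be carried without additional energy in the Higgs field. We do not know the limiting dynamics in that regime.

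\end{document}
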